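\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\ssupp}{SS}
\def\Bun{\textup{Bun}}
\def\hBun{\widehat{\Bun}}
\def\Sph{\textup{Sph}}
\def\Spr{\textup{Spr}}
\def\Gr{\textup{Gr}}
\def\IC{\textup{IC}}
\def\Wa{W_{\textup{aff}}}
\def\pH{{}^{p}\textup{H}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\frg{\mathfrak{g}}
\def\frl{\mathfrak{l}}
\def\dG{\check{G}}
\def\dg{\check{\mathfrak{g}}}
\def\Or{\mathbb{O}}
\def\dO{\check{\mathbb{O}}}
\def\dN{\check{\mathcal{N}}}
\def\cA{\mathcal{A}}
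\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cT{\mathcal{T}}
\def\OF{\mathcal{O}_F}
\def\bG{\mathbf{G}}
\def\bI{\mathbf{I}}
\def\bP{\mathbf{P}}
\def\bc{\mathbf{c}}
\def\ov{\overline}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\title[Wave front sets of automorphic sheaves]{The global Springer action and wave front sets of automorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D24, 14H60, 20C08, 22E57}

\begin{document}

\begin{abstract}
A constructible complex on $\Bun_G$ with nilpotent singular support determines nilpotent orbits of $G$, through the Higgs fields in its singular support. It also determines nilpotent orbits of the dual group, through the action of the spherical Hecke category. We prove that the former are the Barbasch--Vogan duals of the latter. This extends a theorem of F\ae rgeman and Raskin from the regular orbit to all orbits. As consequences, the wave front set of an irreducible automorphic sheaf is the closure of one special orbit, and bounded Hecke eigensheaves satisfy geometric forms of conjectures of Arthur and of Jiang.

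The proof computes both invariants from the global Springer action on characteristic cycles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple group over $\C$, with Lie algebra $\frg$ and Weyl group $W$. Consider the intersection complex of a Schubert variety. The nilpotent orbits met by its singular support fill out the closure of a single orbit, and this orbit is special \cite{BV,Jo}. Springer theory reads the orbit off from the $W$-module generated by the characteristic cycle.

Now let $X$ be a connected smooth projective curve over $\C$, and let $\Bun_G$ be the stack of $G$-bundles on $X$. Yun \cite{Y1} constructed an action of the affine Weyl group on the cohomology of parabolic Hitchin fibers. In \cite{Y2} he described its spherical part in terms of the Higgs field, when that field is generically regular semisimple. We study the opposite case of the zero fiber, the global nilpotent cone. Its top homology contains the characteristic cycles of automorphic sheaves. There the Springer action is induced by Hecke functors, and the spherical part lifts to the spherical Hecke category. Our question is what this category knows about the Higgs field.

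Let $\cF$ be a constructible complex on $\Bun_G$. Its singular support $\ssupp(\cF)\subset T^*\Bun_G$ consists of Higgs bundles $(E,\varphi)$. If all these $\varphi$ are nilpotent, we define the {\em wave front set} $\WF(\cF)\subset\frg$ to be the closure of the union of the orbits of the values $\varphi(y)$, for $(E,\varphi)\in\ssupp(\cF)$ and $y\in X$.

Let $\dG$ be the dual group and $\dN\subset\dg$ its nilpotent cone. At each point $x\in X$ the spherical Hecke category $\Sph$ acts on complexes by convolution $\star$. By the derived Satake equivalence \cite{BF}, every $\cK\in\Sph$ has a support in $\dg$ (see \S\ref{ss:satake}). We define the {\em Arthur set} $\Art_x(\cF)$ to be the union of the nilpotent orbits $\dO$ such that
\[
\cK\star\cF\neq0\quad\text{for some $\cK\in\Sph$ supported on }\ov{\dO}.
\]
It is open in $\dN$. It locates $\cF$ with respect to the filtration by nilpotent orbits coming from \cite{AG}, and its minimal orbits play the role of Arthur's $\textup{SL}_2$. For example, $0\notin\Art_x(\cF)$ means that $\cF$ is anti-tempered.

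Let $d$ be the Barbasch--Vogan duality \cite{BV}. It is an order-reversing map from the nilpotent orbits of $\dg$ onto the special nilpotent orbits of $\frg$.

\begin{theorem}[Global Main Theorem]\label{th:global}
Let $\cF$ be a constructible complex on $\Bun_G$ with nilpotent singular support. Then $\Art(\cF)=\Art_x(\cF)$ does not depend on $x$, and
\[
\WF(\cF)=\bigcup_{\dO\subset\Art(\cF)}\ov{d(\dO)}.
\]
\end{theorem}

In particular, $\cF$ is anti-tempered if and only if no Higgs field in $\ssupp(\cF)$ is generically regular. That case is due to F\ae rgeman and Raskin \cite{FR}. It is central to their non-vanishing theorem for Whittaker coefficients, which is used in the proof of the geometric Langlands conjecture.

The theorem on Schubert varieties recalled above has the following global counterpart.

\begin{theorem}\label{th:irr}
Let $\cF$ be an irreducible perverse sheaf on $\Bun_G$. Then $\Art_x(\cF)$ has a unique minimal orbit $\dO$. If $\ssupp(\cF)$ is nilpotent, then $\WF(\cF)$ is the closure of the single special orbit $d(\dO)$.
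\end{theorem}

For classical $p$-adic groups the specialness of wave front sets is a theorem of M\oe glin \cite{Mo}. The uniqueness of the orbit fails for $p$-adic groups \cite{Ts}.

Theorem \ref{th:global} follows from a finer statement at one point, which needs no nilpotence. Let $F=\C((\varpi))$ be the local field at $x$ and $\OF$ its ring of integers. A Higgs field has an expansion $\gamma\,d\varpi/\varpi$ at $x$, with $\gamma\in\varpi\frg(\OF)$. Let $\bP$ be a standard parahoric subgroup, with reductive quotient $L_\bP$ and Weyl group $W_\bP$. Consider the affine Springer fiber \cite{KL}
\[
\Spr_{\bP,\gamma}=\{g\in G(F)^\circ/\bP\mid \Ad(g^{-1})\gamma\in\Lie\bP\},
\]
where $G(F)^\circ$ is the neutral component of the loop group. Reducing $\Ad(g^{-1})\gamma$ gives a nilpotent orbit in $\frl_\bP=\Lie L_\bP$. Let $\WF_{x,\bP}(\cF)$ be the closure of the union of these orbits, taken over all Higgs bundles in $\ssupp(\cF)$ and all $g\in\Spr_{\bP,\gamma}$. A two-sided cell $c$ of $W_\bP$ determines a special orbit $\Or_c\subset\frl_\bP$ and an orbit $\dO_c\subset\dN$; see Appendix \ref{a:cells}.

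\begin{theorem}[Local Main Theorem]\label{th:local}
For every constructible complex $\cF$ on $\Bun_G$ and every standard parahoric $\bP$,
\[
\WF_{x,\bP}(\cF)=\bigcup_{c\subset W_\bP,\ \dO_c\subset\Art_x(\cF)}\ov{\Or_c}.
\]
Moreover, $\dO_c\subset\Art_x(\cF)$ if and only if $\Or_c\subset\WF_{x,\bP}(\cF)$.
\end{theorem}

Every orbit in $\dN$ is of the form $\dO_c$ for some $\bP$ and $c$. So the singular support determines the whole Arthur set, including the non-special orbits that $d$ does not distinguish.

\subsection{Application}
A cocharacter $h:\Gm\to\dG$ grades each representation $V=\bigoplus_n V_n$ of $\dG$. Let $\IC_V\in\Sph$ be the perverse sheaf attached to $V$. We say that $\cF$ is {\em of type $h$} at $x$ if, for every $V$, there is an isomorphism
\begin{equation}\label{eq:eigen}
\IC_V\star\cF\cong\bigoplus_n V_n\otimes\cF[-n].
\end{equation}
Every Hecke eigensheaf with a cohomologically graded eigenvalue has this property. Ordinary eigensheaves have type $0$, and the constant sheaf has the type of the principal $\textup{SL}_2$. For a nilpotent orbit $\dO$, let $h_{\dO}$ be its dominant Jacobson--Morozov cocharacter.

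\begin{theorem}\label{th:eigen}
Let $\cF\neq0$ be a constructible complex of type $h$ at $x$, with finitely many nonzero perverse cohomology sheaves. Then $h$ is conjugate to $h_{\dO}$ for a unique nilpotent orbit $\dO$, and $\dO$ is the unique minimal orbit of $\Art_x(\cF)$. If $\ssupp(\cF)$ is nilpotent, then
\[
\WF(\cF)=\ov{d(\dO)}.
\]
\end{theorem}

The first assertion is a geometric form of Arthur's prediction that the failure of temperedness is governed by an $\textup{SL}_2$. The last is a geometric form of Jiang's conjecture \cite{Ji}, that $d(\dO)$ is the sharp bound for the Fourier coefficients of an Arthur packet of type $\dO$. We obtain both the bound and its attainment. Our results concern sheaves in characteristic zero, and we make no claim about automorphic forms.

\subsection{Idea of the proof}
A perverse sheaf $\cF$ has a characteristic cycle, which generates a module $M$ under the global Springer action of the affine Weyl group $\Wa$. We compute both sides of Theorem \ref{th:local} from $M$.

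On the one hand, the supports of the cycles in $M$ fill out entire affine Springer fibers. Classical Springer theory for $L_\bP$ then expresses $\WF_{x,\bP}(\cF)$ through the restriction of $M$ to $W_\bP$. On the other hand, convolution with a tilting sheaf on the affine Grassmannian is $t$-exact. Hence it kills $\cF$ as soon as it kills the characteristic cycle. By a theorem of Bezrukavnikov \cite{B1}, tilting sheaves detect supports in $\dN$. So the Arthur set records which two-sided cells of $\Wa$ act nontrivially on $M$. Positivity of characteristic cycles lets us compare the two descriptions. Finally we move $x$ to a point where a given Higgs field has its generic type. Moving the point is the device of \cite{Y2}, and here it is justified by \cite{NY}.

Several ingredients have precedents. The link between exact functors, cells and special orbits comes from the theory of primitive ideals, and Dhillon and F\ae rgeman \cite{DF} develop singular support for categories acted on by $G$. Wave front sets of $p$-adic representations are computed by parahoric restriction in \cite{BM,CMO}. Taylor \cite{Ta} describes the kernel of Whittaker averaging on automorphic sheaves by singular support. For automorphic functions, the filtration by dual nilpotent orbits and its relation to Hecke eigenvalues are studied in \cite{GLR,OAI}.

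\subsection{Convention}
Sheaves have complex coefficients. A constructible complex on a stack is bounded and algebraically constructible on each open substack of finite type. Functors are derived, and $t$-exactness refers to the perverse $t$-structure. Integrals are taken with respect to the compactly supported Euler characteristic.

\subsection{Notations for $G$}
Put $\bG=G(\OF)$, and fix an Iwahori subgroup $\bI\subset\bG$. The pro-unipotent radical of a parahoric $\bP$ is $\bP^+$. A simple reflection $s\in\Wa$ defines a parahoric $\bP_s\supset\bI$. Let $W^f\subset\Wa$ be the set of $w$ of minimal length in $wW$. The neutral component of the affine Grassmannian $\Gr$ is $\Gr^\circ$. We identify Lie algebras with their duals by invariant forms. The Kazhdan--Lusztig basis $\{b_w\}$ of $\Z[\Wa]$, and the facts (C1)--(C5) about cells, are recalled in Appendix \ref{a:cells}.

\section{Springer action on Lagrangian cycles}

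\subsection{Characteristic cycles}
For a smooth stack $Y$, let $\Con(Y)$ be the space of real-valued constructible functions. The characteristic cycle map $\CC$ identifies it with the space of conic Lagrangian cycles in $T^*Y$. We write $\ssupp(\psi)$ for the support of $\CC(\psi)$, and call $\psi$ {\em effective} if $\CC(\psi)\geq0$. Signs are chosen so that the Euler characteristic function $\chi(\cF)$ of a perverse sheaf is effective. Then $\ssupp(\chi(\cF))=\ssupp(\cF)$. We use the formulas for $\CC$ under smooth pullback and proper direct image \cite[Chapter IX]{KS}. The singular support of a complex is the union of those of its perverse cohomology sheaves.

\subsection{The action}
Let $\hBun$ classify $G$-bundles with a trivialization on the formal disk at $x$. The loop group acts on it from the left, and we put $\Bun_K=K\backslash\hBun$. A covector on $\Bun_\bP$ is a Higgs field on $X-\{x\}$ whose expansion $\gamma\,d\varpi/\varpi$ has $\gamma\in\Lie\bP^+$. The formula
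\[
(w\psi)(z)=\int_{g\in\bI w\bI/\bI}\psi(g^{-1}z)
\]
gives an action on $\Con(\Bun_\bI)$ of the Iwahori--Hecke algebra at $q=1$, that is, of $\Wa$. If $\pi_s:\Bun_\bI\to\Bun_{\bP_s}$ is the projection, then $1+s=\pi_s^*\pi_{s*}$.

Under $\CC$ this is the Springer action of \cite{L2,Y1} on Lagrangian cycles, up to the sign character; compare \cite{BBMY}. We shall use only the formula above.

\subsection{Finite Springer theory with parameters}
Let $L$ be a connected reductive group, with flag variety $\cB$ and Weyl group $W_L$. For an irreducible representation $\rho$ of $W_L$, let $\Or_\rho$ be its orbit under the Springer correspondence. We normalize it so that the trivial representation goes to the zero orbit.

Let $C$ be a closed union of nilpotent orbits, with preimage $\widetilde C\subset T^*\cB$. Let $e_C\in\R[W_L]$ be the central idempotent which projects onto the $\rho$ with $\Or_\rho\subset C$. For a smooth variety $S$, the group $W_L$ acts on $\Con(S\times\cB)$ by convolution along $\cB$. Call $\psi$ {\em $C$-bounded} if $\ssupp(\psi)\subset T^*S\times\widetilde C$.

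\begin{lemma}\label{l:finite}
A function $\psi\in\Con(S\times\cB)$ is $C$-bounded if and only if $e_C\psi=\psi$.
\end{lemma}
\begin{proof}
Suppose first that $S$ is a point and $\psi$ is constant on the Schubert cells of some Borel subgroup. Then the assertion is the construction of the Springer correspondence from the Steinberg variety \cite[\S3.5]{CG}, combined with the equivariance of $\CC$ \cite{KT}.

Next, $C$-boundedness is preserved by smooth pullback and proper direct image in the variable $S$. It is also preserved under extension by zero across a divisor $\{f=0\}$ of $S$. Indeed, the cycle of the extension is $\lim_{t\to0}(\CC(\psi)+t\,d\log f)$ by \cite[Theorem 3.2]{Gi}, and $\widetilde C$ is closed. Hence it is preserved under multiplication by constructible functions on $S$, under restriction to a point of $S$, and under integration over an affine space.

Suppose that $e_C\psi=\psi$. Then
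\[
\psi(s,b)=\int_{b'\in\cB}\psi(s,b')\,k(b',b),\qquad k(b',\cdot)=e_C\mathbf 1_{b'}.
\]
The kernel $k$ is $L$-invariant. By the first paragraph it is $C$-bounded, with $b'$ as the parameter. By the second, $\psi$ is $C$-bounded.

Conversely, let $\psi$ be $C$-bounded, and fix $(s,b)$. Let $N$ be the unipotent radical of the stabilizer of $b$, and put $\ov\psi(b')=\int_{n\in N}\psi(s,nb')$. Since $\widetilde C$ is $L$-stable, $\ov\psi$ is $C$-bounded. It is also $N$-invariant, so $e_C\ov\psi=\ov\psi$. The operation $\psi\mapsto\ov\psi$ commutes with $W_L$ and satisfies $\ov\psi(b)=\psi(s,b)$. Thus $(e_C\psi)(s,b)=\psi(s,b)$.
\end{proof}

\subsection{The module of a perverse sheaf}\label{ss:M}
Let $\cF$ be perverse on $\Bun_G$. Let $\phi\in\Con(\Bun_\bI)$ be the pullback of $(-1)^{\dim\bG/\bI}\chi(\cF)$. It is effective and $W$-invariant. Put
\[
M=\R[\Wa]\,\phi.
\]
We shall see in Lemma \ref{l:exact}, independently of the next proposition, that $M$ is spanned by effective functions.

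\begin{prop}\label{p:springer}
The set $\WF_{x,\bP}(\cF)$ is the union of the $\ov{\Or_\rho}$, where $\rho$ runs over the irreducible constituents of $M|_{W_\bP}$.
\end{prop}
\begin{proof}
Let $(E,\varphi)\in\ssupp(\cF)$ have expansion $\gamma\,d\varpi/\varpi$. Since $\gamma$ is topologically nilpotent, $\Ad(g^{-1})\gamma\in\Lie\bI^+$ for all $g\in\Spr_{\bI,\gamma}$. So modification at $x$ maps $\Spr_{\bI,\gamma}$ to $T^*\Bun_\bI$. Let $\Lambda$ be the union of all these images, and let $\Lambda'=\bigcup_{\psi\in M}\ssupp(\psi)$. We claim that $\Lambda=\Lambda'$.

Let $D_s\subset T^*\Bun_\bI$ be the divisor of covectors pulled back from $\Bun_{\bP_s}$. The map $p_s:D_s\to T^*\Bun_{\bP_s}$ is a $\mathbb P^1$-bundle, and we call its fibers {\em $s$-lines}. We have
\begin{equation}\label{eq:push}
\CC((1+s)\psi)=-p_s^*p_{s*}\bigl(D_s\cdot\CC(\psi)\bigr).
\end{equation}
The set $\Lambda$ contains $\ssupp(\phi)$, and it contains every $s$-line that it meets. Hence $\Lambda'\subset\Lambda$.

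The set $\Lambda'$ also contains every $s$-line $\ell$ that it meets. To see this, choose an effective $\psi\in M$ such that $\ssupp(\psi)$ meets $\ell$. We may assume that the intersection is finite. A Lagrangian subvariety contained in $D_s$ is a union of $s$-lines. So near $\ell$ the divisor $D_s$ meets $\ssupp(\psi)$ properly, and $p_s$ is finite on the intersection. All multiplicities are positive, so nothing cancels in \eqref{eq:push}. Thus $\ell\subset\ssupp((1+s)\psi)$.

Now take $g\in\Spr_{\bI,\gamma}$. Join the chambers $\bI$ and $g\bI g^{-1}$ by a minimal gallery in an apartment. An affine root which is positive on both ends is positive on every chamber of the gallery. So $\gamma$ lies in the Lie algebra of the pro-unipotent radical of each of these chambers. For two adjacent chambers, the intersection of these Lie algebras is the one attached to their common panel. Hence $g$ is joined to the base point by a chain of $s$-lines. This proves $\Lambda\subset\Lambda'$.

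Smooth locally on $\Bun_\bP$, the stack $\Bun_\bI$ is the product of a smooth variety with the flag variety of $L_\bP$. The moment map of the second factor is given by reduction to $\frl_\bP$. Also $\Spr_{\bI,\gamma}\to\Spr_{\bP,\gamma}$ is surjective. Therefore $\WF_{x,\bP}(\cF)\subset C$ if and only if every element of $M$ is $C$-bounded in such charts. By Lemma \ref{l:finite}, this means that $e_C$ acts on $M$ as the identity.
\end{proof}

\section{The spherical Hecke category and tilting sheaves}

\subsection{Supports}\label{ss:satake}
Let $\Sph=D^b_{\bG}(\Gr)$, with objects of finite-dimensional support. Let $A=\Sym(\dg[-2])$, with zero differential. By \cite{BF}, $\Sph$ is monoidally equivalent to the category of perfect $\dG$-equivariant dg $A$-modules, and $\IC_V$ corresponds to $V\otimes A$. The cohomology of the module attached to $\cK$ is
\[
H(\cK)=\bigoplus_{V\text{ irreducible}}V\otimes\Ext^*(\IC_V,\cK).
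\]
Its support is the closed invariant cone $\supp\cK\subset\dg$. We have $\cK\star\cK'\cong\cK'\star\cK$, and this object is supported on $\supp\cK\cap\supp\cK'$.

\begin{lemma}\label{l:thick}
If $\cK\star\cF=0$ and $\supp\cK'\subset\supp\cK$, then $\cK'\star\cF=0$.
\end{lemma}
\begin{proof}
We work with dg modules. Let $\xi:\mathcal I\to A$ be the fiber of the coevaluation $A\to\cK^\vee\otimes\cK$. Then $\xi\otimes\cK=0$. The objects on which some tensor power of $\xi$ vanishes form a thick subcategory.

After forgetting equivariance, $\cK'$ lies in the thick subcategory generated by $\cK$, by Hopkins' theorem for graded rings \cite[\S3]{CI}. The forgetful functor is faithful because $\dG$ is reductive. So $\xi^{\otimes n}\otimes\cK'=0$ equivariantly for some $n$, and $\cK'$ is a summand of $\cK'\otimes\textup{cone}(\xi^{\otimes n})$. This cone is an iterated extension of the objects $\mathcal I^{\otimes i}\otimes\cK^\vee\otimes\cK$, all of which kill $\cF$.
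\end{proof}

Every orbit closure is the support of an object. Taking direct sums, we deduce that
\begin{equation}\label{eq:kill}
\supp\cK\subset\dN-\Art_x(\cF)\quad\Longrightarrow\quad\cK\star\cF=0.
\end{equation}

\subsection{Tilting sheaves}\label{ss:tilt}
The $\bI^+$-orbits on $\Gr^\circ$ are affine spaces indexed by $W^f$. Let $\Delta_w$, $\nabla_w$ and $\cT_w$ be the standard, costandard and indecomposable tilting perverse sheaves in $\mathcal D=D^b_{\bI^+}(\Gr^\circ)$. Put $\delta=\cT_1$. Euler characteristics of stalks identify $K_0(\mathcal D)$ with $\Z[\Wa/W]$. We use the following results.
\begin{enumerate}
\item[(T1)] One has $[\cT_w]=b_w[\delta]$; see \cite{Y3}.
\item[(T2)] For each simple reflection $s$, left convolution with the free-monodromic tilting sheaf defines a self-adjoint endofunctor $\Xi_s$ of $\mathcal D$. It commutes with right convolution, preserves tilting sheaves, and acts by $b_s$ on $K_0(\mathcal D)$; see \cite{BY}.
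\item[(T3)] The $A$-module $\bigoplus_VV\otimes\Ext^*_{\bI^+}(\IC_V,\cT_u)$ has support $\ov{\dO_u}$ if $u$ has minimal length in $WuW$, and is zero otherwise.
\end{enumerate}
Under the equivalence of \cite{ABG}, the module in (T3) is the cohomology of the small quantum group with coefficients in a tilting module. The algebra $A$ acts through the corresponding $\Ext$-algebra of $\delta$, which is $\C[\dN]$. The support is computed in \cite{B1}.

For $w\in W^f$, define a functor from complexes on $\Bun_G$ to complexes on $\Bun_{\bI^+}$ by
\[
\Phi_w(\cF)=\cT_w\star\cF\,[r],\qquad r=\dim\bG/\bI^+.
\]

\begin{lemma}\label{l:exact}
The functor $\Phi_w$ is $t$-exact. If $\cF$ is perverse and $\phi$ is as in \S\ref{ss:M}, then $b_w\phi$ is effective for all $w\in\Wa$. It is zero if $w\notin W^f$. For $w\in W^f$, it is zero if and only if $\Phi_w(\cF)=0$.
\end{lemma}
\begin{proof}
The orbit indexed by $y\in W^f$ gives a Hecke correspondence, with projections $p$ to $\Bun_{\bI^+}$ and $q$ to $\Bun_G$. The map $p$ is a fibration in affine spaces of dimension $\ell(y)$. The map $q$ is smooth of relative dimension $\ell(y)+r$. We have
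\[
\Delta_y\star\cF=p_!q^*\cF[\ell(y)],\qquad \nabla_y\star\cF=p_*q^*\cF[\ell(y)].
\]
By Artin's theorem, $p_!$ is left $t$-exact and $p_*$ is right $t$-exact. Since $\cT_w$ has both a standard and a costandard filtration, $\Phi_w$ is $t$-exact.

By (T1), $\chi(\Phi_w(\cF))$ is the pullback of $(-1)^{\dim\bI/\bI^+}b_w\phi$. This gives the assertions for $w\in W^f$, because a nonzero perverse sheaf has a nonzero effective cycle. If $w\notin W^f$, then $b_ws=-b_w$ for some simple reflection $s\in W$, whereas $s\phi=\phi$.
\end{proof}

\subsection{Adjoints}
For $\cK\in\mathcal D$, the functor $\cK\star-$ has a right adjoint. Up to a shift, it is $*$-convolution with the pullback of the Verdier dual of $\cK$ under $g\mapsto g^{-1}$. By associativity, its composite with $\cK'\star-$ is convolution with an object $\cE(\cK,\cK')\in\Sph$. The same adjunction on the affine Grassmannian gives
\begin{equation}\label{eq:inner}
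\Hom_{\Sph}(\mathcal S,\cE(\cK,\cK'))=\Hom_{\bI^+}(\cK\star\mathcal S,\cK').
\end{equation}
Put $\cA_u=\cE(\delta,\cT_u)$ and $\cE_w=\cE(\cT_w,\cT_w)$. Then $H(\cA_u)$ is the module in (T3). If $\Phi_w^R$ denotes the right adjoint of $\Phi_w$, then $\Phi_w^R\Phi_w=\cE_w\star-$.

\begin{prop}\label{p:crit}
Let $w\in W^f$. Then $\supp\cE_w\subset\ov{\dO_w}$. For every constructible complex $\cF$,
\[
\dO_w\subset\Art_x(\cF)\iff\Phi_w(\cF)\neq0\iff\cE_w\star\cF\neq0.
\]
\end{prop}
\begin{proof}
Let $w=s_1\cdots s_k$ be a reduced word. By (T1) and (T2), $\cT_w$ is a summand of $\Xi_{s_1}\cdots\Xi_{s_k}\delta$. By \eqref{eq:inner}, $\cE_w$ is then a summand of $\cE(\delta,\Xi_{s_k}\cdots\Xi_{s_1}\cT_w)$. This is a direct sum of objects $\cA_u$ with $u\leq_Lw$. The bound on the support follows from (T3) and (C1).

The second equivalence holds for any functor with a right adjoint. If $\cE_w\star\cF\neq0$, then $\dO_w\subset\Art_x(\cF)$ by definition.

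It remains to show that $\Phi_w(\cF)=0$ implies $\dO_w\not\subset\Art_x(\cF)$. By (C2), the left cell of $w$ contains an element $u$ which has minimal length in $WuW$. Choose $y$ such that $b_u$ occurs in $b_yb_w$. Let $\phi$ be attached to a perverse cohomology sheaf of $\cF$. By Lemma \ref{l:exact}, $b_yb_w\phi=0$. The left side is a non-negative combination of effective functions, so $b_u\phi=0$. Therefore $\Phi_u(\cF)=0$, and so $\cA_u\star\cF=0$. Since $\supp\cA_u=\ov{\dO_w}$, Lemma \ref{l:thick} finishes the proof.
\end{proof}

By (C1) and (C2), every orbit in $\dN$ equals $\dO_w$ for some $w\in W^f$. Since $\Phi_w$ is $t$-exact, and $\Phi_1$ is a shifted pullback, we obtain:

\begin{cor}\label{c:perv}
The set $\Art_x(\cF)$ is the union of the sets $\Art_x(\pH^i\cF)$. It is nonempty if $\cF\neq0$, and it does not depend on the uniformizer at $x$.
\end{cor}

\section{Proof of the local main theorem}

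\begin{lemma}\label{l:cells}
Let $\cF$ be perverse, and let $M$ be as in \S\ref{ss:M}. For any $w\in\Wa$, we have $b_wM\neq0$ if and only if $\dO_w\subset\Art_x(\cF)$.
\end{lemma}
\begin{proof}
We have $b_wM=0$ if and only if $b_yb_wb_z\phi=0$ for all $y,z$. By positivity and Lemma \ref{l:exact}, this means that $\Phi_u(\cF)=0$ for all $u\in W^f$ with $u\leq_{LR}w$. By (C1), (C2) and Proposition \ref{p:crit}, it means that $\ov{\dO_w}$ is disjoint from the open set $\Art_x(\cF)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:local}}
By Corollary \ref{c:perv}, it suffices to prove the displayed equality when $\cF$ is perverse. Call a two-sided cell $c$ of $W_\bP$ {\em active} if $b_wM\neq0$ for some $w\in c$. By Lemma \ref{l:cells}, this is equivalent to $\dO_c\subset\Art_x(\cF)$, and it then holds for every $w\in c$. In view of Proposition \ref{p:springer}, we must prove
\[
\bigcup_{\rho\subset M|_{W_\bP}}\ov{\Or_\rho}=\bigcup_{c\text{ active}}\ov{\Or_c}.
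\]

Let $\rho$ occur in $M|_{W_\bP}$, and let $c$ be the cell whose cell module $[c]$ contains $\rho$. Some $b_w$ with $w\in c$ acts nontrivially on $\rho$, so $c$ is active. By (C3), $\Or_\rho\subset\ov{\Or_c}$.

For the other inclusion, (C3) allows us to take $c$ minimal among the active cells for $\leq_{LR}$. Then, for each $y\in\Wa$, applying elements of $[c]$ to $b_y\phi$ gives a well-defined $W_\bP$-linear map $[c]\to M$. Let $\sum_{w\in c}a_wb_w$ be the vector in (C4). Choose $w$ with $a_w>0$, and $y$ with $b_wb_y\phi\neq0$. All the functions $b_{w'}b_y\phi$ are effective, so this vector has nonzero image in $M$. Hence $E_c$ occurs in $M|_{W_\bP}$. Since $\Or_{E_c}=\Or_c$, the equality follows.

Finally, suppose that $\Or_c\subset\WF_{x,\bP}(\cF)$. Then $\Or_c\subset\ov{\Or_{c'}}$ for some $c'$ with $\dO_{c'}\subset\Art_x(\cF)$. By (C3) and (C1), $\dO_{c'}\subset\ov{\dO_c}$. The Arthur set is open, so it contains $\dO_c$. The converse is part of the equality just proved.\qed

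\subsection{Proof of the first assertion of Theorem \ref{th:irr}}\label{ss:irr}
Let $\dO_w$ and $\dO_u$, with $w,u\in W^f$, be minimal orbits in $\Art_x(\cF)$. The right adjoint of a $t$-exact functor is left $t$-exact. So $\cE_w\star\cF$ lies in perverse degrees $\geq0$. The unit $\cF\to\cE_w\star\cF$ is nonzero and $\cF$ is irreducible. Hence $\cF$ embeds in $\pH^0(\cE_w\star\cF)$.

Since $\Phi_u$ is $t$-exact and $\Phi_u(\cF)\neq0$, we get $\Phi_u(\cE_w\star\cF)\neq0$. Thus $\cE_u\star\cE_w\star\cF\neq0$. The object $\cE_u\star\cE_w$ is supported on $\ov{\dO_u}\cap\ov{\dO_w}$. By \eqref{eq:kill}, this intersection meets $\Art_x(\cF)$. Minimality forces $\dO_u=\dO_w$.\qed

\section{From local to global}

In this section $\cF$ has nilpotent singular support.

\begin{lemma}\label{l:move}
The set $\Art_x(\cF)$ does not depend on $x$.
\end{lemma}
\begin{proof}
Let $X'\subset X$ be a nonempty open subset with an \'etale coordinate. Letting $x$ vary in $X'$ gives a complex $\mathsf H_\cK(\cF)$ on $\Bun_G\times X'$, which is a triangulated functor of $\cK\in\Sph$. For $\cK=\IC_V$, Nadler and Yun \cite{NY} prove that its singular support has zero component in the direction of $X'$. The $\IC_V$ generate $\Sph$, so the same holds for all $\cK$. Hence $\mathsf H_\cK(\cF)$ is locally constant along $X'$, and the vanishing of $\cK\star\cF$ does not depend on $x\in X'$. Such open sets cover $X$, and any two of them meet.
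\end{proof}

\subsection{Proof of Theorem \ref{th:global}}
Let $Z$ be the union of the $\ov{d(\dO)}$ for $\dO\subset\Art(\cF)$. Call a standard parahoric $\bP$ {\em hyperspecial} if it is conjugate to $\bG$ under $G_{\textup{ad}}(F)$. The conjugating element can be chosen to normalize $\bI$, and it identifies $\frl_\bP$ with $\frg$. Since $\Art(\cF)$ is open, (C5) shows that $Z$ is unchanged if we use only special orbits $\dO$. Theorem \ref{th:local}, (C1), (C5) and Lemma \ref{l:move} now give
\[
\WF_{x,\bP}(\cF)=Z\quad\text{for all $x\in X$ and all hyperspecial $\bP$.}
\]

Let $\gamma$ come from a point of $\ssupp(\cF)$, and let $g\in\Spr_{\bG,\gamma}$. The arc $\Ad(g^{-1})\gamma$ lies generically in the closed invariant cone $\WF(\cF)$. So does its reduction. Hence $Z\subset\WF(\cF)$.

Conversely, let $(E,\varphi)\in\ssupp(\cF)$, and let $\Or$ be the orbit of $\varphi$ at the generic point of $X$. It suffices to show that $\Or\subset Z$. Choose $x$ with $\varphi(x)\in\Or$, and fix $e\in\Or$. The orbit map $G\to\Or$ is smooth. So we can trivialize $E$ on the formal disk in such a way that $\varphi=e\,d\varpi$. Thus $\gamma=\varpi e$.

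There is a cocharacter $\mu$ of $G_{\textup{ad}}$ with $\Ad(\mu(t))e=te$. Indeed, $e$ is distinguished, hence even, in some Levi subalgebra. Choose $\mu$ whose pairings with the simple roots of that Levi are half of the Dynkin labels of $e$.

Then $\gamma$ lies in the Lie algebra of the parahoric $\mu(\varpi)\bG\mu(\varpi)^{-1}$, and its reduction there is $e$. This parahoric equals $g\bP g^{-1}$ for some $g\in G(F)^\circ$ and some standard hyperspecial $\bP$. Hence $\Or\subset\WF_{x,\bP}(\cF)=Z$. This proves Theorem \ref{th:global}. Together with \S\ref{ss:irr}, it also proves Theorem \ref{th:irr}, because $d$ reverses order.\qed

\section{Hecke eigensheaves}

In this section $V$ denotes a representation of $\dG_{\textup{ad}}$. We write $V(\lambda)$ for the irreducible one of highest weight $\lambda$. For cocharacters of a maximal torus of $\dG$, put
\[
(h,h')=\sum_\alpha\alpha(h)\alpha(h'),\qquad h^\flat=\sum_\alpha\alpha(h)\alpha,
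\]
where $\alpha$ runs over the roots of $\dG$. The form is positive definite. If $h$ is dominant, then $h^\flat$ is a dominant weight in the root lattice. The next two lemmas will bound $h$ from above and from below.

\begin{lemma}\label{l:amp}
Let $w\in W^f$. Then $\cT_w\star\IC_V$ is an iterated extension of objects $\cT_u[n]$ with $\dO_u\subset\ov{\dO_w}$. For the terms with $\dO_u=\dO_w$, the integer $n$ is a weight of $h_{\dO_w}$ on $V$.
\end{lemma}
\begin{proof}
We recall the results of \cite{ABG,B1}. There is a triangulated functor $\Psi$ to $\mathcal D$ from the derived category of $\dG_{\textup{ad}}\times\Gm$-equivariant coherent sheaves on the Springer resolution of $\dN$. It turns the grading twist $\langle1\rangle$ into the shift $[1]$, and tensoring with $V$ into $-\star\IC_V$. The heart of the exotic $t$-structure has finite length, and is stable under tensoring with $V$ (see also \cite{MR}). Its simple objects are $\mathsf E_u\langle n\rangle$ for $u\in W^f$ and $n\in\Z$, and $\Psi(\mathsf E_u)=\cT_u$. The Grothendieck group is the antispherical module of the Hecke algebra. The classes of the $\mathsf E_u$ form its Kazhdan--Lusztig basis, up to signs, and $V$ acts by the central element $z_V$.

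Apply $\Psi$ to a composition series of $\mathsf E_w\otimes V$. The composition factors are read off from the product of $z_V$ with the basis element of $w$. The assertion follows from (C1) and Lemma \ref{l:center}.
\end{proof}

\begin{lemma}\label{l:cov}
Let $\dO\neq0$ and $h_0=h_{\dO}$. For large $k$, the polynomials on $\dg$ of degree $k(h_0,h_0)/2$ contain a copy of $V(kh_0^\flat)^*$ which does not vanish on $\dO$.
\end{lemma}
\begin{proof}
Grade $\dg$ by $h_0$, and let $Q$ be the parabolic subgroup with Lie algebra $\dg_{\geq0}$. For $y\in\dg_{\geq2}$ with degree two component $y_2$, put
\[
f(y)=\prod_{j\geq1}\det\bigl(\ad(y_2)^j:\dg_{-j}\to\dg_j\bigr)^j.
\]
This is a $Q$-semi-invariant of character $h_0^\flat$ and degree $(h_0,h_0)/2$. It is nonzero exactly on the open $Q$-orbit $\dO\cap\dg_{\geq2}$.

Let $v_0\in V(h_0^\flat)$ be a highest weight vector. The formula $(g,y)\mapsto f(y)gv_0$ defines an equivariant map on the resolution $\dG\times^Q\dg_{\geq2}$ of $\ov{\dO}$. Its components are functions on the normalization of $\ov{\dO}$ which vanish over the boundary. For large $k$, their $k$-fold products lie in the conductor, and so are functions on $\ov{\dO}$. These products span a copy of $V(kh_0^\flat)^*$. Lift it to $\dg$ by complete reducibility.
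\end{proof}

\subsection{Proof of Theorem \ref{th:eigen}}
We may assume that $h$ is dominant. Let $\cF$ lie in perverse degrees $[-N,N]$. Let $\dO=\dO_w$, with $w\in W^f$, be any minimal orbit of $\Art_x(\cF)$, and put $h_0=h_{\dO}$. We will show that $h=h_0$. Since $h_{\dO}$ determines $\dO$, this gives the first two assertions. The last then follows from Theorem \ref{th:global}.

Take $V=V(kh^\flat)$, and consider
\[
\Phi_w(\IC_V\star\cF)=(\cT_w\star\IC_V)\star\cF\,[r].
\]
By minimality, $\Phi_u(\cF)=0$ whenever $\dO_u$ lies in the boundary of $\dO$. So Lemmas \ref{l:exact} and \ref{l:amp} place this complex in degrees at most $N+k(h,h_0)$. By \eqref{eq:eigen}, it has the nonzero summand $\Phi_w(\cF)[-k(h,h)]$. Thus $k(h,h)-N\leq N+k(h,h_0)$. Letting $k$ grow, we obtain
\begin{equation}\label{eq:upper}
(h,h)\leq(h,h_0).
\end{equation}

Next we prove
\begin{equation}\label{eq:lower}
(h_0,h_0)\leq(h,h_0).
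\end{equation}
We may assume $\dO\neq0$. The complex $\cG=\cE_w\star\cF$ is nonzero, bounded below and of type $h$. Let $a$ be its lowest perverse degree. Take $V=V(kh_0^\flat)^*$ as in Lemma \ref{l:cov}. It lies in $A$ in cohomological degree $m=k(h_0,h_0)$.

Let $\cK\in\Sph$ be the Koszul complex of $V\subset A$. It has a filtration starting with $A$, whose graded pieces are $\wedge^iV\otimes A[i-mi]$. Its support misses $\dO$, so $\cK\star\cE_w$ is supported on the boundary of $\dO$. By \eqref{eq:kill}, $\cK\star\cG=0$. Hence $\cG$ is an iterated extension of the complexes
\[
\IC_{\wedge^iV}\star\cG\,[i-mi-1],\qquad i\geq1.
\]
The lowest weight of $h$ on $V$ is $-k(h,h_0)$. So the $i$-th complex lies in degrees at least
\[
a+1+i\bigl(m-k(h,h_0)-1\bigr).
\]
If \eqref{eq:lower} failed, all these numbers would exceed $a$. This contradicts the definition of $a$.

Adding \eqref{eq:upper} and \eqref{eq:lower} gives $(h-h_0,h-h_0)\leq0$. Hence $h=h_0$.\qed

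\appendix

\section{Cells and nilpotent orbits}\label{a:cells}

\subsection{Affine cells}
Let $P_{y,w}$ be the Kazhdan--Lusztig polynomials, and put
\[
b_w=\sum_y(-1)^{\ell(y)}P_{y,w}(1)\,y\in\Z[\Wa].
\]
The structure constants of this basis are non-negative. We write $u\leq_Lw$ if $b_u$ occurs in some $b_yb_w$, and $u\leq_{LR}w$ if it occurs in some $b_yb_wb_z$. The equivalence classes are the left and two-sided cells.
\begin{enumerate}
\item[(C1)] Lusztig's bijection attaches an orbit $\dO_w\subset\dN$ to the two-sided cell of $w$. Every two-sided cell meets some $W_\bP$, and is stable under the normalizer of $\bI$ in $G_{\textup{ad}}(F)$; see \cite[IV, Theorem 4.8]{L1} and \cite{LX}. One has $u\leq_{LR}w$ if and only if $\dO_u\subset\ov{\dO_w}$ \cite[Theorem 4]{B2}.
\item[(C2)] Each two-sided cell meets $W^f$ in exactly one left cell \cite{LX}. The distinguished involution $u$ of this left cell has minimal length in $WuW$.
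\end{enumerate}

\subsection{Finite cells}
Let $c$ be a two-sided cell of $W_\bP$, and put $\dO_c=\dO_w$ for $w\in c$. The cell module $[c]$ is the real span of the $b_w$ with $w\leq_{LR}c$ in $W_\bP$, modulo those with $w<_{LR}c$. Each irreducible representation of $W_\bP$ occurs in exactly one cell module. Up to isomorphism, $[c]$ has one special constituent $E_c$. We put $\Or_c=\Or_{E_c}$, in the normalization used in Lemma \ref{l:finite}. Thus the cell of the longest element gives the sign representation and the regular orbit.
\begin{enumerate}
\item[(C3)] The map $c\mapsto\Or_c$ is a bijection onto the special orbits of $\frl_\bP$. One has $c'\leq_{LR}c$ if and only if $\Or_c\subset\ov{\Or_{c'}}$ \cite{BV,Ge}. If $\rho$ occurs in $[c]$, then $\Or_\rho\subset\ov{\Or_c}$ \cite[Proposition 2.2]{GM}.
\item[(C4)] The $E_c$-isotypic part of $[c]$ contains a nonzero vector $\sum_{w\in c}a_wb_w$ with all $a_w\geq0$ \cite{L3}.
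\item[(C5)] For $\bP=\bG$, the $\dO_c$ are the special orbits of $\dg$, and $\Or_c=d(\dO_c)$; see \cite[IV]{L1} and \cite{BV}. Every orbit in $\dN$ lies in the closure of a special orbit with the same image under $d$.
\end{enumerate}

\subsection{The center}
Let $\mathcal H$ be the Hecke algebra of $\Wa$ over $\Z[v^{\pm1}]$, with $q=v^2$ and Kazhdan--Lusztig basis $\{C_w\}$. Bernstein attaches a central element $z_V$ to each representation $V$ of $\dG_{\textup{ad}}$.

\begin{lemma}\label{l:center}
Suppose that $u$ and $w$ lie in the same two-sided cell $\bc$, and that $v^nC_u$ occurs in $z_VC_w$. Then $n$ is a weight of $h_{\dO_w}$ on $V$.
\end{lemma}
\begin{proof}
We use \cite[II--IV]{L1}. Let $J_\bc$ be the asymptotic ring of $\bc$, with basis $\{t_w\}$. The cell module of $\mathcal H$ is $J_\bc[v^{\pm1}]$, with $C_w$ corresponding to $\pm t_w$. The algebra $\mathcal H$ acts on it through Lusztig's homomorphism. This sends $z_V$ to a sum $\sum_nv^nz_n$, with each $z_n$ central in $J_\bc$.

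On a simple complex $J_\bc$-module, this sum acts by the trace of $s\,h_{\dO_w}(v)$ on $V$. Here $s$ is a semisimple element which centralizes $h_{\dO_w}$ and does not depend on $v$. If $n$ is not a weight, then $z_n$ kills every simple module. Since $J_\bc\otimes\C$ is finite over a finitely generated central subalgebra, $z_n$ is nilpotent.

Let $*$ be the anti-involution $t_w\mapsto t_{w^{-1}}$. The ring $J_\bc$ has a trace $\tau$ for which the $t_w$ are orthonormal under $\tau(ab^*)$. Hence it has no nonzero self-adjoint nilpotent element. Applying this to $z_nz_n^*$ gives $z_n=0$.
\end{proof}

\end{document}
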